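\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem*{theo}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Sk}{\mathfrak{S}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\un}[1]{\underline{#1}}

\begin{document}
\sloppy

\title{Actions of the group of homeomorphisms of a manifold on manifolds of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setlength{\parskip}{6pt}

\begin{abstract}
Let $M$ be a closed simply connected manifold which is not a sphere. We describe the actions of $\Homeo_0(M)$ on connected manifolds $N$ of any dimension. When $N$ is closed, every non-trivial action is obtained from the natural action on a flat bundle $(M^k\times F)/\Sk_k$, where $\Sk_k$ acts freely on $F$, by collapsing acyclic sets above the diagonals. Consequently there is no global fixed point, the homology of $M$ is a direct summand of that of $N$, and $\Homeo_0(M)$ acts non-trivially on no sphere and no Euclidean space. The description extends to arbitrary fundamental groups under a condition on intersection numbers.
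\end{abstract}

\section{Introduction}

Let $M$ be a closed connected topological manifold, and let $\Homeo_0(M)$ be the group of its homeomorphisms which are isotopic to the identity. Whittaker \cite{Whi} showed that the algebraic structure of this group determines $M$, and Filipkiewicz \cite{Fil} did the same for diffeomorphism groups. The next problem is to describe all the morphisms $\Homeo_0(M)\to\Homeo(N)$, that is, all the actions on other manifolds. Rubin \cite{Rub} asked under which assumptions such an embedding forces $M$ to be, in some sense, a continuous image of $N$. In the smooth category, Hurtado \cite{Hur} answered a question of Ghys \cite{Ghy} by proving that $\dim N\geq\dim M$ is necessary.

Militon \cite{Mil} solved the problem when $M$ is the circle and $N$ is the annulus or the torus. The orbits he finds are spaces of configurations of one or two points of the circle, and much of his work consists in understanding how they are glued together. Mann \cite{Man} then proved that all actions of $\Homeo_0(M)$ on manifolds are continuous, and Chen and Mann obtained the following general result.

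\begin{theo}[Chen and Mann \cite{CM}]
Each orbit of an action of $\Homeo_0(M)$ on a manifold $N$ is a point or the image, under a continuous injection, of a covering space of a configuration space $\Conf_j(M)$. If $N$ is connected, $\dim N<2\dim M$ and there is no global fixed point, then $N$ is a flat bundle $(\tM\times F)/\pi_1(M)$ over $M$.
\end{theo}

They also completed Militon's classification for surfaces. Chen \cite{Che} obtained more precise results in the range $\dim N<2\dim M$ when $M$ carries a free action of a finite group. In this range, only configurations of at most one point can occur. In higher dimensions the points of a configuration can collide, they can disappear, and orbits of different types can accumulate on each other. Chen and Mann single out the problem of gluing the orbits in \cite[Section 1.2]{CM}.

\begin{question}\label{question}
How can the orbits be assembled into a manifold $N$, when there is no restriction on the dimension of $N$?
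\end{question}

We answer this question for every simply connected $M$ other than a sphere, and for a class of manifolds with arbitrary fundamental group. The requirement that $N$ be a manifold turns out to be very restrictive. Points never disappear, each point of a configuration has a well defined multiplicity, and the collisions are, up to an acyclic map, those which occur in a Cartesian power $M^k$. In particular, a closed $N$ maps equivariantly onto a symmetric power of $M$, which answers Rubin's question for these manifolds.

Section 2 presents the model actions, the main theorem and its consequences. In Section 3 we show that collisions have well defined limits, for any action on a compact space of finite dimension. Section 4 describes the actions on manifolds in which no point disappears. These two sections apply to every closed $M$ of dimension at least $3$. In Section 5 we use intersection numbers in $M$ to prove that points do not disappear. The last section explains why the hypotheses are needed and what remains open.

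\section{Description of the model actions}

Manifolds are topological, second countable and without boundary. Cohomology is sheaf cohomology, which agrees with \v{C}ech cohomology on our spaces and with singular cohomology on manifolds. A compact space is \emph{acyclic} if it has the integral cohomology of a point.

From now on $M$ is a closed connected manifold of dimension $m\geq3$ and $G=\Homeo_0(M)$. Let $\pi:\tM\to M$ be the universal covering and $\Pi$ its deck group. An \emph{isotopy} is a path $(g_t)$ in $G$ starting at the identity. It has a unique lift $(\tilde g_t)$ to $\tM$ starting at the identity, and this lift commutes with $\Pi$. Let $Z\subset\Pi$ be the group of endpoints of lifts of loops. Thus each $g\in G$ has a preferred lift $\tilde g$, defined up to $Z$.

The group $G$ acts on products $M\times F$, trivially on $F$, and it acts diagonally on $M^k$. The models combine these two constructions. Fix $k\geq1$. The group $\Gamma=\Pi^k\rtimes\Sk_k$ acts properly on $\tM^k$, with quotient the symmetric power $\Sym^k M$. We embed $Z$ diagonally in $\Pi^k$. For $a\in\tM^k$, put
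$$\un a=\{\pi(a_1),\dots,\pi(a_k)\}\subset M,\qquad\text{and let}\qquad C=\{a\in\tM^k:\ \#\un a=k\}.$$
Given an action of $\Gamma$ on a space $F$ for which $Z$ acts trivially, set
$$Q(F)=(\tM^k\times F)/\Gamma,\qquad Q^\circ=(C\times F)/\Gamma .$$
The formula $g[a,x]=[\tilde g a,x]$ defines an action of $G$ on $Q(F)$, and the projection $Q(F)\to\Sym^kM$ is equivariant.

Suppose that $F\times\R^{mk}$ is a manifold. A \emph{model} is a $G$-invariant open set $Q$, with $Q^\circ\subset Q\subset Q(F)$, such that $\Gamma$ acts freely on the preimage of $Q$ in $\tM^k\times F$. A model is a manifold. When $M$ is simply connected, the compact models are the manifolds $(M^k\times F)/\Sk_k$, where $F$ is compact and $\Sk_k$ acts freely on $F$. The space $\Conf_k(M)$ is an example of a non-compact model.

Our hypothesis on $M$ is the following one.

\begin{itemize}
\item[(I)] The manifold $M$ is oriented, and there are a prime $p$, an integer $0<d<m$ and classes $A\in H_d(\tM;\F_p)$, $B\in H_{m-d}(\tM;\F_p)$ such that the intersection number of $\pi_*A$ and $\pi_*B$ in $M$ is not zero.
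\end{itemize}

Since $H_1(\tM)=0$, this forces $2\leq d\leq m-2$. A closed simply connected manifold which is not a sphere is not a homology sphere, by the Poincar\'e conjecture. It therefore satisfies (I), by Poincar\'e duality. So does its connected sum with any closed oriented manifold.

\begin{theorem}\label{main}
Suppose that $M$ satisfies \emph{(I)}. For every non-trivial action of $G$ on a connected manifold $N$, there are an integer $k\geq1$, a model $Q\subset Q(F)$ and a proper equivariant surjection $\Phi:Q\to N$ with the following properties.
\begin{enumerate}
\item The map $\Phi$ sends $Q^\circ$ homeomorphically onto a dense open subset of $N$, whose preimage is $Q^\circ$.
\item All the fibres of $\Phi$ are acyclic.
\item The projection $Q\to\Sym^kM$ is equal to $\mu\circ\Phi$ for a continuous equivariant map $\mu:N\to\Sym^kM$.
\end{enumerate}
If $N$ is compact, then $F$ is compact and $Q=Q(F)$.
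\end{theorem}

By the Vietoris--Begle theorem, $\Phi$ induces an isomorphism in cohomology. We will see in Section 6 that $\Phi$ need not be a homeomorphism, nor even a cell-like map.

\begin{corollary}\label{cor1}
In the situation of Theorem \ref{main}, the action has no global fixed point and $H^d(N;\F_p)\neq0$. In particular, $N$ is neither a sphere nor a Euclidean space. If $N$ is compact, then $\mu$ is onto.
\end{corollary}

\begin{corollary}\label{cor2}
Suppose that $M$ is simply connected and is not a sphere, and that $G$ acts non-trivially on a connected manifold $N$.
\begin{enumerate}
\item The group $H_i(M;\Z)$ is a direct summand of $H_i(N;\Z)$ for $i<m$, and also for $i=m$ if $N$ is compact. The manifold $N$ is not aspherical.
\item If $N$ is compact, it has the cohomology ring of $(M^k\times F)/\Sk_k$, for some $k\geq1$ and some free action of $\Sk_k$ on a compact space $F$.
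\item If $N$ is compact and $\dim N\leq2m$, the action is conjugate either to the product action on some $M\times F$ or to the diagonal action on $M\times M$.
\end{enumerate}
\end{corollary}

The group $\Homeo_0(\mathbb S^m)$ acts on $\mathbb S^m$ and, by coning, on $\R^{m+1}$. Hence, \emph{for $M$ simply connected, $\Homeo_0(M)$ acts non-trivially on some sphere or some Euclidean space if and only if $M$ is a sphere.}

\begin{proof}[Proof of the corollaries]
The group $G$ has no fixed point on $\Sym^kM$, so it has none on $N$. If $N$ is compact, $\mu$ is onto because $Q=Q(F)$.

Let $R$ be a countable abelian group and $\beta\in H^i(M;R)$, with $i\geq1$. Represent $\beta$ by a map from $M$ to a topological abelian group of type $K(R,i)$. Adding the values of this map at the $k$ points gives a class $s\beta\in H^i(\Sym^kM;R)$. Fix $c\in C$ and $x\in F$, and put $\iota(z)=\Phi[(z,c_2,\dots,c_k),x]$. The map $\iota$ is defined on the complement $\tM'$ in $\tM$ of the $\Pi$-orbits of $c_2,\dots,c_k$, and on all of $\tM$ if $N$ is compact. We have
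$$\iota^*\mu^*(s\beta)=\pi^*\beta .$$
Moreover $H_i(\tM')\to H_i(\tM)$ is bijective for $i\leq m-2$. Taking for $\beta$ the Poincar\'e dual of $\pi_*B$ proves Corollary \ref{cor1}.

Suppose that $M$ is simply connected. Take $R=H_i(M;\Z)$ and a class $\beta$ whose evaluation map is the identity of $R$. Then $\mu^*(s\beta)$ provides a left inverse of $\iota_*$ in degree $i$. As $H_{m-1}(M;\Z)=0$, this gives the direct summands. The map $\iota$ has a simply connected source and is not null-homotopic, so $N$ is not aspherical. The second statement follows from the Vietoris--Begle theorem.

Finally, $\dim N\leq 2m$ implies $k\leq2$. If $k=1$, then $N\cong Q^\circ=M\times F$. If $k=2$, then $F$ is finite. The fibres of $\Phi$ are finite and connected, so $\Phi$ is a homeomorphism. As $N$ is connected, $F$ is a single free orbit of $\Sk_2$, and $Q=M\times M$.
\end{proof}

\section{Supports and collisions}

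In this section $X$ is a compact metrizable space of finite covering dimension, on which $G$ acts non-trivially by homeomorphisms. We prove the following theorem, which does not require (I).

\begin{theorem}\label{factor}
There are an integer $k\geq1$, an action of $\Gamma$ on a compact space $E$ for which $Z$ acts trivially, and a continuous equivariant surjection $Q(E)\to X$.
\end{theorem}

Here is the plan. Each point of $X$ depends only on a finite subset of $M$, and moving this subset defines a map $C\times E\to X$. The main step is to extend this map to the diagonals. The resulting formula is similar to the description of functors of finite degree on compact spaces \cite{Bas}.

We use two known results.

\begin{theo}[Mann {\cite[Theorem 1.2]{Man}}]
Every morphism from $G$ to a separable topological group is continuous.
\end{theo}

\begin{theo}[Chen and Mann {\cite[Section 2]{CM}}]
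Let $G'$ be a closed subgroup of $G$. Suppose that, for some $n$, no continuous map from the $n$-disc to $G$ induces an injective map to $G/G'$. Then there is a finite set $S\subset M$ such that $G'$ is contained in the setwise stabilizer of $S$ and contains the identity component of this stabilizer. The space $G/G'$ is a covering space of $\Conf_{\#S}(M)$.
\end{theo}

By the first theorem, the action on $X$ is continuous. The second one then applies to the stabilizer $G_x$ of any point $x\in X$, since $X$ contains no disc of dimension greater than $\dim X$. We denote the corresponding finite set by $\sigma(x)$ and call it the \emph{support} of $x$. It is the set of points of $M$ whose $G_x$-orbit is finite. Thus $\sigma(gx)=g\sigma(x)$, and $m\cdot\#\sigma(x)\leq\dim X$.

\begin{lemma}\label{support}
\begin{enumerate}
\item If an isotopy $(g_t)$ fixes $\sigma(x)$ pointwise, then $g_1x=x$.
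\item For every open set $U\subset M$, the set $\{x:\ \sigma(x)\cap U\neq\emptyset\}$ is open.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is part of the above theorem. Suppose that $x_i\to x$ and that no $\sigma(x_i)$ meets $U$. An isotopy supported in $U$ fixes every $x_i$. So it fixes $x$ and preserves the finite set $\sigma(x)$. Hence $\sigma(x)$ does not meet $U$.
\end{proof}

Let $k\geq1$ be the largest cardinality of a support. Forgetting one coordinate at a time exhibits $C$ as an iterated fibre bundle whose fibres are complements of closed discrete sets in $\tM$. As $m\geq3$, the space $C$ is simply connected.

For $a\in C$, let $E_a=\{x\in X:\ \sigma(x)\subset\un a\}$. This set is compact by Lemma \ref{support}. Given $a,a'\in C$, choose an isotopy such that $\tilde g_1a=a'$, and let
$$\tau_{a'a}:E_a\to E_{a'}$$
be the restriction of the action of $g_1$. Such an isotopy exists because $g\mapsto(g\pi(a_i))_i$ is a fibre bundle from $G$ to the space of ordered configurations. If $(g'_t)$ is another choice, the two paths $\tilde g_ta$ and $\tilde g'_ta$ are homotopic in $C$. By homotopy lifting, $g_1^{-1}g'_1$ is the endpoint of an isotopy which fixes $\un a$ pointwise. So $\tau_{a'a}$ is well defined. It satisfies
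$$\tau_{a''a'}\tau_{a'a}=\tau_{a''a},\qquad \tau_{\gamma a',\gamma a}=\tau_{a'a}\quad(\gamma\in\Gamma).$$

Fix $c\in C$ and put $E=E_c$. The formula $\gamma x=\tau_{c,\gamma c}(x)$ defines an action of $\Gamma$ on $E$. The group $Z$ acts trivially, as one sees by computing $\tau_{zc,c}$ with a loop in $G$. Define
$$\Phi:C\times E\to X,\qquad\Phi(a,x)=\tau_{ac}(x).$$
This map is continuous, since the above fibre bundle has local sections.

\begin{proposition}\label{collision}
The map $\Phi$ extends continuously to $\tM^k\times E$.
\end{proposition}

The idea of moving one convergent sequence onto another by a single homeomorphism comes from \cite[Section 4.2]{Mil}.

\begin{proof}
Fix $(a,x)\in\tM^k\times E$. Choose a sequence $(b^l)$ in $C$ which converges to $a$, such that $\un{b^l}\cap\un a=\emptyset$ and such that $\Phi(b^l,x)$ converges to some point $y_0$. Let $(a^n,x^n)$ be any sequence in $C\times E$ which converges to $(a,x)$ and for which $\Phi(a^n,x^n)$ has a limit $y$. Since $X$ is compact and $C$ is dense, it is enough to prove that $y=y_0$.

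After a small perturbation, we may assume that $\un{a^n}\cap\un a=\emptyset$. By Lemma \ref{support}, $\sigma(y)\subset\un a$. Choose disjoint coordinate balls of radius $1$ centred at the points of $\un a$. For $0<s<r\leq1$, let $D(s,r)$ be the union of the open shells of radii $s$ and $r$ in these balls. We choose indices $l_i,n_i\to\infty$ and radii $1=r_1>r_2>\cdots\to0$, taking at each step first $l_i$, then $n_i$, then $r_{i+1}$, so that:
\begin{itemize}
\item the sets $\un{b^{l_i}}$ and $\un{a^{n_i}}$ are contained in $D(r_{i+1},r_i)$;
\item for each $\nu$, the $\nu$-th coordinates of $b^{l_i}$ and $a^{n_i}$ lie in the lifted ball centred at $a_\nu$;
\item the distance between $\Phi(b^{l_i},x^{n_i})$ and $\Phi(b^{l_i},x)$ is less than $1/i$.
\end{itemize}
A shell is a connected manifold of dimension at least $2$. So there is an isotopy with compact support in $D(r_{i+1},r_i)$ whose lift sends $a^{n_i}$ to $b^{l_i}$. These isotopies have disjoint supports which shrink to $\un a$. They fit together into an isotopy $(g_t)$ which fixes $\un a$ pointwise, and
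$$g_1\Phi(a^{n_i},x^{n_i})=\Phi(b^{l_i},x^{n_i})$$
for all $i$. In the limit, $g_1y=y_0$. But $g_1y=y$ by Lemma \ref{support}.
\end{proof}

We still denote the extension by $\Phi$. For $x\in E$, let $J(x)=\{i:\ \pi(c_i)\in\sigma(x)\}$.

\begin{lemma}\label{properties}
Let $a\in\tM^k$ and $x\in E$.
\begin{enumerate}
\item For $\gamma\in\Gamma$ and $g\in G$, we have $\Phi(\gamma a,\gamma x)=\Phi(a,x)$ and $\Phi(\tilde ga,x)=g\Phi(a,x)$.
\item The support of $\Phi(a,x)$ is contained in $\{\pi(a_i):\ i\in J(x)\}$, with equality if $a\in C$.
\item The point $\Phi(a,x)$ does not depend on the coordinates $a_i$ with $i\notin J(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in C$, the first two statements follow from the definitions. Two points of $C$ with the same coordinates $a_i$, $i\in J(x)$, are joined by a path in $C$ along which these coordinates are constant. So the third statement holds on $C$, by Lemma \ref{support}(1). All three pass to the limit, the second one by Lemma \ref{support}(2).
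\end{proof}

The map $\Phi$ therefore descends to an equivariant map $Q(E)\to X$. It is onto because every point of $X$ lies in some $E_a=\tau_{ac}(E)$. This proves Theorem \ref{factor}.

\section{Actions with continuous support}

Let $G$ act non-trivially on a connected manifold $N$ of dimension $n$. We apply Section 3 to the one-point compactification $X=N^+=N\cup\{\infty\}$, and we keep its notation. We give the set of finite subsets of $M$ the Hausdorff topology, the empty set being isolated. The aim of this section is the following theorem, in which (I) is not assumed.

\begin{theorem}\label{continuous}
If $\sigma$ is continuous on $N$, then the conclusions of Theorem \ref{main} hold.
\end{theorem}

We first identify the points whose support has $k$ elements with $Q^\circ$. We then use Poincar\'e duality in a small ball of $N$ to show that certain cohomology classes vanish near a fibre of $\Phi$. This vanishing first excludes the fixed points of $\Gamma$, and then it implies that the fibre is acyclic. Sections 4.1 and 4.2 do not use the continuity of $\sigma$, and will be needed again in Section 5.

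We refer to \cite{Bre} for the following facts. If $T$ is a closed subset of dimension at most $s$ in a locally compact separable metrizable space $V$, then $H^i_c(T)=0$ for $i>s$. Hence
\begin{equation}\label{excision}
H^i_c(V-T)\to H^i_c(V)\ \text{ is onto for } i>s \text{ and injective for } i>s+1.
\end{equation}
In particular, an $n$-manifold is orientable as soon as the complement of a closed subset of dimension at most $n-2$ is orientable. For an oriented $n$-manifold $V$ and a field $\K$, the space $H^i(V;\K)$ is the dual of $H_c^{n-i}(V;\K)$, and restriction to an open subset is dual to extension by zero.

\subsection{The generic points}

Let
$$N_k=\{x\in N:\ \#\sigma(x)=k\},\qquad F=\{x\in N:\ \sigma(x)=\un c\}.$$
By Lemma \ref{support}, $N_k$ is open in $N$ and $F$ is open in $E$. The set $F$ is non-empty and $\Gamma$-invariant. By Lemma \ref{properties}, the preimage of $N_k$ in $\tM^k\times E$ is $C\times F$.

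The induced map $Q^\circ\to N_k$ is onto. It is injective: if $\Phi(a,x)=\Phi(a',x')$, then $\un a=\un{a'}$, so $a'=\gamma a$ for some $\gamma$, and then $x'=\gamma x$. It is proper because $Q(E)$ is compact. So it is a homeomorphism, and $C\times F$ is a covering space of $N_k$. It follows that $F\times\R^{mk}$ and
$$P=\tM^k\times F$$
are manifolds of dimension $n$.

Taking the product with $\R$ raises the covering dimension by exactly one \cite{Mor}, so $\dim F=n-mk$. Consequently
\begin{equation}\label{dimension}
\dim\{(a,x)\in P:\ \#\un a\leq j\}\leq n-m(k-j).
\end{equation}
An open map with discrete fibres between separable metrizable spaces does not raise the dimension \cite[Section 1.12]{Eng}. So the same bound holds for the image of this set in the quotient of $P$ by any subgroup of $\Gamma$.

\subsection{Two consequences of duality}

In this subsection we assume only that \emph{$F$ is closed in $N$}. The closure $\overline F$ of $F$ in $N^+$ is then contained in $F\cup\{\infty\}$, and $\Phi(a,\infty)=\infty$ for all $a$. Let $Q$ be the preimage of $N$ in the compact space $Q(\overline F)$. It is an invariant open subset of $Q(F)$ which contains $Q^\circ$ as a dense subset. If $N$ is compact, then $F$ is compact and $Q=Q(F)$.

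From now on $\Phi$ also denotes the proper map $Q\to N$. By \eqref{dimension}, $\dim(Q-Q^\circ)\leq n-m$.

\begin{lemma}\label{degree}
The map $\Phi:Q\to N$ is onto and its fibres are connected. The set $N_k$ is dense in $N$.
\end{lemma}

\begin{proof}
Let $O\subset N$ be a connected open set and let $V$ be a non-empty open and closed subset of $\Phi^{-1}(O)$. We claim that $\Phi(V)=O$. Use coefficients in $\F_2$. The generator of $H^n_c(O)$ comes from any open ball in $O$. Take this ball inside $\Phi(V\cap Q^\circ)$. The pullback of the generator is then non-zero in $H^n_c(V\cap Q^\circ)$, and so in $H^n_c(V)$ by \eqref{excision}. If the closed set $\Phi(V)$ were not $O$, we could take the ball disjoint from it, and the pullback would be zero. This proves the claim.

With $O=N$, we find that $\Phi$ is onto, and so $N_k$ is dense. If the fibre of a point $y$ were disconnected, then by properness $\Phi^{-1}(O)$ would split into two non-empty open sets for a small ball $O$ around $y$. Both would map onto $O$. This is impossible, as each point of $O\cap N_k$ has only one preimage.
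\end{proof}

\begin{lemma}\label{duality}
Let $O\subset N$ be an open set homeomorphic to $\R^n$, let $\K$ be a field and let $i\geq1$. Consider open sets $O'$ and $V$ with
$$O\cap N_k\subset O'\subset O,\qquad\Phi^{-1}(O')\subset V\subset\Phi^{-1}(O).$$
Suppose that the fibres above $O'$ are acyclic, that $V$ is a manifold, and that $\Phi^{-1}(O)-V$ is empty or has dimension at most $n-i-2$. Then the restriction
$$H^i(V;\K)\to H^i(\Phi^{-1}(O');\K)$$
is zero.
\end{lemma}

\begin{proof}
The manifold $V$ is orientable, since $V\cap Q^\circ\cong O\cap N_k$ is orientable and has a complement of dimension at most $n-3$. By the Vietoris--Begle theorem, every class in $H^{n-i}_c(\Phi^{-1}(O'))$ is pulled back from $H_c^{n-i}(O')$. Its extension by zero to $\Phi^{-1}(O)$ is thus pulled back from $H^{n-i}_c(O)=0$. So the composition
$$H^{n-i}_c(\Phi^{-1}(O'))\to H^{n-i}_c(V)\to H^{n-i}_c(\Phi^{-1}(O))$$
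is zero. The second arrow is injective by \eqref{excision}. Hence the first one is zero, and so is its dual.
\end{proof}

\subsection{Fibres above the diagonals}

We now assume that $\sigma$ is continuous, and prove Theorem \ref{continuous}. The set $F$ is closed in $N$, so the previous subsection applies. The equality $\sigma(\Phi[a,x])=\un a$ holds on $Q^\circ$, and therefore on $Q$.

It follows that the projection $Q\to\Sym^kM$ takes finitely many values on each fibre of $\Phi$. By Lemma \ref{degree}, it is constant on each fibre. As a proper surjection is a quotient map, we obtain the continuous equivariant map $\mu$. It remains to prove the next proposition.

\begin{proposition}\label{fibres}
For every $y\in N$, the group $\Gamma$ acts freely on the preimage of $\Phi^{-1}(y)$ in $P$, and $\Phi^{-1}(y)$ is acyclic.
\end{proposition}

We argue by descending induction on $j=\#\sigma(y)$. The case $j=k$ was treated in Section 4.1, so let $j<k$.

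Choose $a\in\tM^k$ above $\mu(y)$ such that coordinates with the same projection are equal. This divides $\{1,\dots,k\}$ into $j$ blocks. The stabilizer $\Lambda$ of $a$ in $\Gamma$ is the product of the symmetric groups of the blocks. Take disjoint coordinate balls around the points of $\sigma(y)$. Their lifts give a neighbourhood $W\cong(\R^m)^k$ of $a$, in which $a$ is the origin and $\Lambda$ permutes the factors. The space $(W\times F)/\Lambda$ is the preimage in $Q(F)$ of a neighbourhood of $\mu(y)$, and
$$\Phi^{-1}(y)=(\{0\}\times Y)/\Lambda=:\overline Y$$
for a compact $\Lambda$-invariant set $Y\subset F$. Write $W=W_0\oplus W_1$, where $W_0$ is the fixed subspace of $\Lambda$ and $W_1$ is its orthogonal complement. Put
$$e=\dim W_1=m(k-j)\geq3 .$$

Let $O\cong\R^n$ be a neighbourhood of $y$ so small that $\Phi^{-1}(O)\subset(W\times F)/\Lambda$. Let $O'$ be the open set of points of $O$ whose support has more than $j$ elements. Then
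$$\Phi^{-1}(O')=\Phi^{-1}(O)-(W_0\times F)/\Lambda .$$
By the induction hypothesis, $\Lambda$ acts freely above $O'$, so that $\Phi^{-1}(O')$ is a manifold, and the fibres above $O'$ are acyclic. By \eqref{dimension}, the complement of $\Phi^{-1}(O')$ in $\Phi^{-1}(O)$ has dimension at most $n-e$. Lemma \ref{duality}, with $V=\Phi^{-1}(O')$, gives
\begin{equation}\label{vanishing}
H^i(\Phi^{-1}(O');\K)=0\qquad\text{for }1\leq i\leq e-2\text{ and every field }\K.
\end{equation}

\begin{lemma}
The group $\Lambda$ acts freely on $Y$.
\end{lemma}

\begin{proof}
Suppose that an element $h$ of prime order $\ell$ fixes a point $x\in Y$. If $S$ is a small sphere centred at the origin of $W_1$, then $S\times\{x\}$ lies above $O'$. So $h$ has no fixed point on $S$. This means that $h$ is transitive on each block. Every block therefore has $1$ or $\ell$ elements. As $j<k$, one of them has $\ell$ elements, and $e\geq m(\ell-1)$.

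Consider the permutation representation of $\Lambda$ on this block, over $\R$ if $\ell=2$ and over $\mathbb C$ if $\ell$ is odd. It defines a flat vector bundle $\lambda$ on $\Phi^{-1}(O')$. Let $u=w_1(\lambda)$ if $\ell=2$, and let $u$ be the reduction of $c_{\ell-1}(\lambda)$ modulo $\ell$ otherwise. The degree of $u$ is $1$ or $2(\ell-1)$ respectively. Since $m\geq3$, it is at most $m(\ell-1)-2\leq e-2$ in both cases. So $u=0$ by \eqref{vanishing}.

Now pull $\lambda$ back by the map $S/\langle h\rangle\to\Phi^{-1}(O')$, $[w]\mapsto[w,x]$. The source is a projective space or a lens space of dimension $e-1$, and the pullback is associated with the regular representation of $\Z/\ell$. If $\ell=2$, its total Stiefel--Whitney class is $1+t$, where $t$ generates $H^1$. If $\ell$ is odd, its total Chern class modulo $\ell$ is
$$\prod_{\nu=0}^{\ell-1}(1+\nu t)=1-t^{\ell-1},$$
where $t$ generates $H^2$. In both cases the pullback of $u$ is non-zero, because its degree is less than $e-1$. This is a contradiction.
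\end{proof}

\begin{lemma}
The space $\overline Y$ is acyclic.
\end{lemma}

\begin{proof}
The set of points of $P$ with trivial stabilizer is open. By the previous lemma and properness, $\Phi^{-1}(O)$ is a manifold when $O$ is small enough. Moreover $\xi=(W_1\times Y)/\Lambda$ is a vector bundle of rank $e$ over $\overline Y$. Let $S(\xi)$ be its sphere bundle. We claim that, for every field $\K$ and every $i\geq1$, the pullback
\begin{equation}\label{pullback}
H^i(\overline Y;\K)\to H^i(S(\xi);\K)\quad\text{is zero.}
\end{equation}
Indeed, a class $u$ on $\overline Y$ extends to a neighbourhood of $\overline Y$ in $Q$, and so to $\Phi^{-1}(O)$ for a small $O$. By Lemma \ref{duality} with $V=\Phi^{-1}(O)$, the extension vanishes on $\Phi^{-1}(O')$. A small disc bundle of $\xi$ lies in $\Phi^{-1}(O)$, and its boundary lies in $\Phi^{-1}(O')$. On this disc bundle, the extension is the pullback of $u$. The claim follows.

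By \eqref{pullback} and the Gysin sequence with coefficients in $\F_2$, we have $H^1(\overline Y;\F_2)=0$. So $\xi$ is orientable and has an Euler class $\chi\in H^e(\overline Y;\Z)$. The Gysin sequence now gives
\begin{equation}\label{gysin}
H^i(\overline Y;\K)=\chi\smile H^{i-e}(\overline Y;\K)\qquad(i\geq1).
\end{equation}
In particular $H^{e-1}(\overline Y;\F_\ell)=0$ for every prime $\ell$. By the Bockstein sequence, $H^e(\overline Y;\Z)$ is torsion-free. On the other hand, $\xi$ becomes trivial on the finite covering $Y$, so $\#\Lambda\cdot\chi=0$ by transfer. Hence $\chi=0$.

By \eqref{gysin}, $H^i(\overline Y;\K)=0$ for all $i\geq1$ and all fields $\K$. The space $\overline Y$ is compact and connected. The case $\K=\mathbb Q$ shows that its reduced integral cohomology is torsion, and the cases $\K=\F_\ell$ show that it is torsion-free. So it vanishes.
\end{proof}

This completes the induction. Proposition \ref{fibres} and Theorem \ref{continuous} are proved.

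\section{Continuity of the support}

Together with Theorem \ref{continuous}, the following result proves Theorem \ref{main}.

\begin{theorem}\label{nodeath}
If $M$ satisfies \emph{(I)}, then $\sigma$ is continuous for every action of $G$ on a connected manifold $N$.
\end{theorem}

The idea of the proof is as follows. Suppose that a point of the support can disappear. Just before it does, let it run along the cycle $A$. This produces a very small cycle in $N$, which is a boundary. But this cycle has a non-zero intersection number with the set of points whose support meets $B$. The difficulty is to show that this last set behaves like a cycle, although we know nothing about the regularity of the locus where points disappear. The situation is related to the fiberings with singularities of Montgomery and Samelson \cite{MS}, \cite{CD}, in which a fibre shrinks to a point.

We may assume that the action is non-trivial, and we use the notation of Section 4.1. We may also assume that $N$ is oriented. Indeed, $\Homeo(N)$ acts on the orientation covering of $N$, and a point of this covering has the same support as its projection.

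Coefficients are in $\F_p$ throughout this section. Let $b\in H^d_c(\tM)$ be the Poincar\'e dual of $B$, and let $\beta\in H^d(M)$ be the Poincar\'e dual of $\pi_*B$. Condition (I) says that
\begin{equation}\label{intersection}
\sum_{\gamma\in\Pi}\langle b,\gamma_*A\rangle=\langle\pi^*\beta,A\rangle\neq0 .
\end{equation}
The classes $A$ and $B$ have degree less than $m$, so they can be represented by cycles which avoid any given closed discrete subset of $\tM$.

\subsection{Points do not disappear away from the diagonals}

\begin{proposition}\label{closed}
The set $F$ is closed in $N$.
\end{proposition}

\begin{proof}
Suppose that $(\overline F-F)\cap N$ is not empty. Choose a point $x_0$ in this set for which $j=\#\sigma(x_0)$ is maximal. We have $j<k$, and we may number the coordinates so that $1\notin J(x_0)$.

Put $\tM_*=\tM-\pi^{-1}(\un c)$. Represent $A$ by a cycle in $\tM_*$. Choose an open set $U$ with compact closure $\overline U\subset\tM_*$ such that $b$ comes from a class of $H^d_c(U)$, still denoted by $b$. By Lemma \ref{support}(2), the point $x_0$ has a neighbourhood $O\cong\R^n$ such that
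\begin{equation}\label{jpoints}
\text{the support of each point of $O$ has at least $j$ points outside $\pi(\overline U)$.}
\end{equation}

Let $\Gamma'=\Pi^{k-1}\rtimes\Sk_{k-1}$ be the subgroup of $\Gamma$ which acts on the last $k-1$ coordinates. Set
$$\overline L=(\tM^{k-1}\times\overline F)/\Gamma',\qquad L=(\tM^{k-1}\times F)/\Gamma',\qquad\partial L=\overline L-L .$$
The spaces $\overline L$ and $\partial L$ are compact, and $\dim L\leq n-m$. The map $\Phi$ induces a map $\Psi:\tM\times\overline L\to N^+$. Let
$$\psi:\overline U\times\overline L\to O^+\cong\mathbb S^n$$
be the composition of $\Psi$ with the map which collapses the complement of $O$ to a point.

\emph{The restriction of $\psi$ to $\overline U\times\partial L$ does not depend on the first variable.} To see this, consider a point $[(a_2,\dots,a_k),x]$ of $\partial L$. If $1\notin J(x)$, apply Lemma \ref{properties}(3). If $1\in J(x)$, then $x\neq\infty$, so $\#J(x)\leq j$ by the choice of $x_0$. For every $a_1\in\overline U$, the support of $\Phi(a,x)$ then has at most $j-1$ points outside $\pi(\overline U)$, by Lemma \ref{properties}(2). By \eqref{jpoints}, $\Phi(a,x)\notin O$, and the value of $\psi$ is the point at infinity.

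Put $O^\circ=O\cap N_k$ and $T=O^+-O^\circ$. Since $\psi(\overline U\times\partial L)\subset T$, we have a map
$$\psi^*:\ H^{n-d}_c(O^\circ)=H^{n-d}(O^+,T)\longrightarrow H^{n-d}(\overline U\times\overline L,\overline U\times\partial L)=H^{n-d}_c(\overline U\times L).$$

\emph{The map $\psi^*$ is zero.} Indeed, $H^{n-d}(O^+)=0$, so each class $\alpha$ in the source is the coboundary $\delta\eta$ of a class $\eta\in H^{n-d-1}(T)$. By what precedes, the pullback of $\eta$ to $\overline U\times\partial L$ comes from a class $\eta'$ on $\partial L$. Hence $\psi^*\alpha$ is the pullback of $\delta\eta'\in H_c^{n-d}(L)$. This group is zero because $n-d>n-m\geq\dim L$.

We now construct a class on which $\psi^*$ does not vanish. For $x\in\overline F$ and $z\in\tM_*$, put $\theta_x(z)=\Phi((z,c_2,\dots,c_k),x)$. The map $\theta_{x_0}$ is constant and equal to $x_0$. So, for $x\in F$ close enough to $x_0$, the map $\theta_x$ sends the cycle $A$ into $O^\circ$. Fix such an $x$, and let $\alpha\in H^{n-d}_c(O^\circ)$ be the Poincar\'e dual of the cycle $\theta_x(A)$.

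Consider the open subset $\widehat N=(C\times F)/\Gamma'$ of $\tM\times L$. The map $\Psi:\widehat N\to N_k$ is a covering, which we use to orient $\widehat N$. The class $\Psi^*\alpha$ on $\widehat N$ is dual to the locally finite sum of all the lifts of $\theta_x(A)$. These lifts are indexed by $\Gamma'\backslash\Gamma\cong\Pi\times\{1,\dots,k\}$. The projection to $\tM$ of the lift with index $(\gamma,1)$ is $\gamma A$. For $i\geq2$, the lift with index $(\gamma,i)$ projects to the point $\gamma c_i$, which is not in $\overline U$.

The preimage under $\psi$ of a compact subset of $O^\circ$ is a compact subset of $\widehat N$. So $\Psi^*\alpha\smile b$ is a class in $H^n_c(\widehat N\cap(U\times L))$, where $b$ is pulled back from the first factor. Its integral is
$$\pm\sum_{\gamma\in\Pi}\langle b,\gamma_*A\rangle ,$$
which is not zero by \eqref{intersection}. The complement of $\widehat N$ in $U\times L$ has dimension at most $n-m$, by \eqref{dimension}. By \eqref{excision}, the image of our class in $H^n_c(U\times L)$ is still non-zero. But this image is $\psi^*\alpha\smile b=0$, a contradiction.
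\end{proof}

\subsection{Points do not disappear in a collision}

By Proposition \ref{closed}, the results of Section 4.2 apply. In particular, $\Phi:Q\to N$ is a proper surjection, and hence a quotient map. Theorem \ref{nodeath} is therefore a consequence of the next proposition.

\begin{proposition}
For every $[a,x]\in Q$, the support of $\Phi[a,x]$ is equal to $\un a$.
\end{proposition}

\begin{proof}
The support is contained in $\un a$ by Lemma \ref{properties}. Suppose that the inclusion is strict at some point of a fibre $\Phi^{-1}(y)$. We will construct a class of degree $d$ on this fibre which contradicts Lemma \ref{duality}. The obvious candidate, the sum of the values of $\beta$ at the $k$ points, fails when the number of points which disappear together is a multiple of $p$. We therefore divide by a power of $p$ first.

Each point of $\Phi^{-1}(y)$ determines an element of $\Sym^kM$, that is, a formal sum of points of $M$. Keep only the part of this sum which lies in $M-\sigma(y)$. These partial sums are not all zero. Let $p^v$ be the largest power of $p$ which divides all their coefficients, and let $l=\lfloor k/p^v\rfloor$. Let $M_y$ be the pointed space obtained from $M\sqcup\{*\}$ by identifying $\sigma(y)$ with $*$. Multiplication by $p^v$, completed by copies of $*$, is an embedding of the compact space $\Sym^lM_y$ in $\Sym^kM_y$. Division by $p^v$ thus gives a continuous map
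$$\Phi^{-1}(y)\to\Sym^lM_y .$$
Represent $\beta$ by a map from $M$ to a topological abelian group of type $K(\F_p,d)$ which vanishes on $\sigma(y)$. It induces a pointed map on $M_y$ and, by summation, a map on $\Sym^lM_y$. We obtain a class $u\in H^d(\Phi^{-1}(y))$.

Choose $[a,x]\in\Phi^{-1}(y)$ and a point $q\in\un a-\sigma(y)$ whose multiplicity is $p^vw$, with $w$ prime to $p$. After applying an element of $\Gamma$, we may assume that the coordinates of $a$ above $q$ are all equal. For $z$ in the connected manifold $\tM'=\tM-\pi^{-1}(\un a-\{q\})$, let $a(z)$ be obtained from $a$ by replacing these coordinates with $z$. There is an isotopy which fixes $\un a-\{q\}$ pointwise and whose lift sends $a$ to $a(z)$. It fixes $\sigma(y)$ pointwise, so it fixes $y$. Hence $z\mapsto[a(z),x]$ maps $\tM'$ into $\Phi^{-1}(y)$. The pullback of $u$ under this map is $w\,\pi^*\beta$, which is non-zero on $A$ by \eqref{intersection}.

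Extend $u$ to $\Phi^{-1}(O)$, for a small neighbourhood $O\cong\R^n$ of $y$. Let $P_O$ be the preimage of $\Phi^{-1}(O)$ in $P$. The map $z\mapsto[a(z),x]$ lifts to $P_O$, so the pullback of $u$ to $P_O$ is not zero. Now $P_O$ is an $n$-manifold. Its open subset $P_O^\circ=P_O\cap(C\times F)$ covers $O\cap N_k$ and has a complement of dimension at most $n-m$. So $P_O$ is orientable. By \eqref{excision} and duality, the restriction $H^d(P_O)\to H^d(P_O^\circ)$ is injective. It follows that $u$ is non-zero on $\Phi^{-1}(O\cap N_k)$.

However, $d\leq m-2$. Lemma \ref{duality}, with $O'=O\cap N_k$ and $V=\Phi^{-1}(O')$, shows that $H^d(\Phi^{-1}(O\cap N_k))=0$. This contradiction completes the proof.
\end{proof}

\section{Case of the spheres and of the remaining manifolds}

We first explain why acyclic maps appear in Theorem \ref{main}. The data in this theorem are determined by the action. The integer $k$ is the largest cardinality of a support, $F$ is the set of points with a given support of that cardinality, and $Q$ and $\Phi$ are then determined by continuity and properness.

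Let $M$ be simply connected, and let $F_0$ be a closed connected smooth manifold which contains an acyclic finite polyhedron $Y$ with non-trivial fundamental group. In $M\times M\times F_0$, collapse each set $\{(q,q)\}\times Y$ to a point. The action of $G$ descends to the quotient $N$. Near a collapsed point, $N$ is locally the product of $\R^m$ with the open cone on $\partial(D^m\times Y')$, where $Y'$ is a regular neighbourhood of $Y$. This boundary is a homology sphere, so $N$ is a manifold by the double suspension theorem \cite{Can}. For this action $\Phi$ is the quotient map, and its non-trivial fibres are not cell-like.

Some hypothesis on $M$ is necessary. The group $\Homeo_0(\mathbb S^m)$ acts by coning on $\R^{m+1}$, and so on $(\R^{m+1})^k$ and on the join of $k$ copies of $\mathbb S^m$. In these examples points of the support do disappear. Thus, for simply connected $M$, condition (I) is necessary and sufficient for the conclusion of Theorem \ref{main}. If $M$ is hyperbolic, the lifted action on the universal cover extends by the identity to an action on $\mathbb S^m$ with global fixed points; see \cite{CM} for surfaces. Finally, the assumption $m\geq3$ in Theorem \ref{continuous} cannot be dropped. The group $\Homeo_0(\mathbb S^2)$ acts with continuous support on $\Sym^k\mathbb S^2=\mathbb{CP}^k$, where $F$ is a point and $\Sk_k$ does not act freely for $k\geq2$.

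When $m\geq3$ and (I) fails, we obtain only a partial description. Theorem \ref{factor} still applies. The largest open set $\Omega\subset N$ on which $\sigma$ is continuous is invariant. It is dense, because it contains every point at which $\#\sigma$ has a local maximum. Theorem \ref{continuous} describes the action on each component of $\Omega$ on which it is non-trivial. What we do not describe is the way these components are attached to $N-\Omega$. For spheres, the above examples suggest the following question.

\begin{question}
Let $m\geq3$. Is every action of $\Homeo_0(\mathbb S^m)$ on a closed connected manifold related by an equivariant acyclic map to an action which is locally modelled on products $(\R^{m+1})^i\times(\mathbb S^m)^j\times F$, with the trivial action on $F$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Bas} V. N. Basmanov, \emph{Covariant functors, retracts, and dimension}, Dokl. Akad. Nauk SSSR 271 (1983), 1033--1036.

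\bibitem{Bre} G. E. Bredon, \emph{Sheaf theory}, second edition, Graduate Texts in Mathematics 170, Springer, 1997.

\bibitem{Can} J. W. Cannon, \emph{Shrinking cell-like decompositions of manifolds. Codimension three}, Ann. of Math. 110 (1979), 83--112.

\bibitem{Che} L. Chen, \emph{Actions of homeomorphism groups of manifolds admitting a nontrivial finite free action}, arXiv:1909.12515.

\bibitem{CM} L. Chen and K. Mann, \emph{Structure theorems for actions of homeomorphism groups}, Duke Math. J. 172 (2023), 915--962; arXiv:1902.05117.

\bibitem{CD} P. E. Conner and E. Dyer, \emph{On singular fiberings by spheres}, Michigan Math. J. 6 (1959), 303--311.

\bibitem{Eng} R. Engelking, \emph{Dimension theory}, North-Holland, 1978.

\bibitem{Fil} R. P. Filipkiewicz, \emph{Isomorphisms between diffeomorphism groups}, Ergodic Theory Dynam. Systems 2 (1982), 159--171.

\bibitem{Ghy} \'E. Ghys, \emph{Prolongements des diff\'eomorphismes de la sph\`ere}, Enseign. Math. 37 (1991), 45--59.

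\bibitem{Hur} S. Hurtado, \emph{Continuity of discrete homomorphisms of diffeomorphism groups}, Geom. Topol. 19 (2015), 2117--2154.

\bibitem{Man} K. Mann, \emph{Automatic continuity for homeomorphism groups and applications}, with an appendix by F. Le Roux and K. Mann, Geom. Topol. 20 (2016), 3033--3056.

\bibitem{Mil} E. Militon, \emph{Actions of the group of homeomorphisms of the circle on surfaces}, Fund. Math. 233 (2016), 143--172; arXiv:1211.0846.

\bibitem{MS} D. Montgomery and H. Samelson, \emph{Fiberings with singularities}, Duke Math. J. 13 (1946), 51--56.

\bibitem{Mor} K. Morita, \emph{On the dimension of product spaces}, Amer. J. Math. 75 (1953), 205--223.

\bibitem{Rub} M. Rubin, \emph{On the reconstruction of topological spaces from their groups of homeomorphisms}, Trans. Amer. Math. Soc. 312 (1989), 487--538.

\bibitem{Whi} J. V. Whittaker, \emph{On isomorphic groups and homeomorphic spaces}, Ann. of Math. 78 (1963), 74--91.

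\end{thebibliography}

\end{document}
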